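\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}

\title{Long-range order along a defect line\\ in the critical planar Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We strengthen the edges of one line, or of a strip of finite width, in the critical random-cluster model on $\Z^2$ with cluster weight $q\in[1,4]$. A finite-size criterion leads to the following results.
\begin{itemize}
\item Such a defect can create an infinite cluster if and only if $q>2$. In particular, the critical three- and four-state Potts models are ordered along a strong enough line, and along a wide enough strip of arbitrarily weak enhancement.
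\item Up to and including the threshold strength, crossing probabilities are non-degenerate and connectivities decay polynomially. Above it, we find the probability of a dual crossing of the defect up to a subpolynomial factor.
\end{itemize}
For $q>2$, a one-dimensional perturbation thus turns a continuous phase transition into a locally discontinuous one.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

A line of modified couplings is the simplest model of a grain boundary in a planar ferromagnet. On its own such a line cannot order at positive temperature. A critical bulk, however, induces long-range interactions along it, and one may ask whether these are strong enough to break the symmetry. We refer to \cite{IPT93} for a review of the physics literature on this question.

We work with the random-cluster representation of the Potts model \cite{Gri06}. Fix $q\in[1,4]$ and set $p_c=\sqrt q/(1+\sqrt q)$. Given an integer $h\ge0$ and $s\in[p_c,1)$, let $p_e=s$ if the edge $e$ has both endpoints in $\Sigma_h:=\Z\times[-h,h]$, and $p_e=p_c$ otherwise. The case $h=0$ is the \emph{defect line}. For a finite subgraph $G$ of $\Z^2$ and a boundary condition $\xi$, the measure $\phi^\xi_{G,s}$ gives $\omega\in\{0,1\}^{E(G)}$ a probability proportional to
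\[
q^{k(\omega^\xi)}\prod_e p_e^{\omega_e}(1-p_e)^{1-\omega_e},
\]
where $k(\omega^\xi)$ is the number of clusters after the wirings prescribed by $\xi$. The free and wired boundary conditions are denoted $0$ and $1$, and $\phi_s$ is the free measure on $\Z^2$. Set
\[
\theta(s):=\phi_s(0\lr\infty),\qquad s_c(q,h):=\inf\{s\in[p_c,1):\theta(s)>0\},
\]
with $\inf\emptyset=1$.

Without the defect, $p_c$ is the critical point \cite{BD12} and the transition is continuous \cite{DST17}. With a defect line, Zhang \cite{Zha94} proved that $s_c=1$ for Bernoulli percolation ($q=1$); see \cite{NW97} for high dimensions. For the Ising model ($q=2$), the exact computations of \cite{Bar79,MP80} give a power-law decay along the line, with an exponent depending on $s$. For $q>2$, scaling theory predicts instead that the line is ordered at the bulk critical temperature \cite{IPT93}.

To our knowledge, this last prediction had not been proved for any $q\in(2,4]$ and any $s<1$. Ott and Velenik \cite{OV18} treated Potts models with a defect line above the critical temperature. At criticality, the closest work is that of Duminil-Copin, Garban and Tassion \cite{DGT23}. They obtained long-range order on ``books'' made of sufficiently many half-planes glued along a line, three pages and a strong spine being enough for the Ising model. We deal with the plane itself, which is the book with two pages.

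\subsection{Main results}

Our first theorem identifies the cluster weights for which a defect can order.

\begin{theorem}\label{thm:1}
Let $q\in[1,4]$ and $h\ge0$. Then $s_c(q,h)<1$ if and only if $q>2$. Moreover, for $q\in(2,4]$, $s_c(q,h)$ tends to $p_c$ as $h\to\infty$.
\end{theorem}

Consider the Potts model with $q\in\{3,4\}$ colours at $\beta_c=\log(1+\sqrt q)$, with coupling $J\ge1$ in $\Sigma_h$ and $1$ elsewhere. It corresponds to $s=1-e^{-\beta_cJ}$. When $s>s_c$, its free Gibbs state $\mathbf P$ satisfies
\begin{equation}\label{eq:potts}
\inf_{x\in\Z\times\{0\}}\mathbf P(\sigma_0=\sigma_x)>\tfrac1q .
\end{equation}
For $h=0$ and $\beta<\beta_c$, correlations along the line decay exponentially for every $J$ \cite{OV18}. The order parameter of a strong line therefore jumps at $\beta_c$.

The second theorem describes both sides of the threshold. Let $\Lambda_n=[-n,n]^2$ and
\[
v_s(n):=\phi_s(\Lambda_n\text{ is not crossed horizontally by an open path}).
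\]
This is the probability that a dual path crosses $\Lambda_n$ from top to bottom, and so cuts the defect. Let $\mu$ be the free critical measure, without defect, on the half-plane $\HH=\Z\times\Z_{\ge0}$, and set
\[
\pi(n):=\mu(0\lr\partial\Lambda_n),\qquad f(n):=n\,\pi(n)^2 .
\]

\begin{theorem}\label{thm:2}
Let $q\in[1,4]$, $h\ge0$ and $s\in[p_c,1)$. There exist $c,C>0$, depending on $q$, $h$ and $s$, such that the following holds for every $n\ge3$.
\begin{enumerate}
\item[(i)] If $s\le s_c$, then $c\le v_s(n)\le1-c$ and $\phi^1_{\Lambda_n,s}(0\lr\partial\Lambda_n)\le Cn^{-c}$.
\item[(ii)] If $s>s_c$, then $c f(n)\le v_s(n)\le Ce^{C(\log\log n)^2}f(n)$, and $f(n)\le Cn^{-c}$.
\end{enumerate}
\end{theorem}

In particular, there is no infinite cluster at the threshold. In the ordered phase, the exponent of $v_s(n)$ depends on neither $s$ nor $h$. With the conformal field theory values for $\pi(n)$, it equals $1/3$ for $q=3$ and $1$ for $q=4$.

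For $q>2$, both theorems rest on a criterion which detects the ordered phase in a single rectangle. For integers $w\ge n\ge1$, let $\cG(w,n)$ be the event that $[0,2w]\times[-n,n]$ is crossed horizontally and $[0,w]\times[-n,n]$ is crossed vertically, by open paths. Set $u_s(w,n):=1-\phi_s(\cG(w,n))$.

\begin{theorem}[the finite-size criterion]\label{thm:3}
For $q\in(2,4]$, there exists $\eta=\eta(q)>0$ such that for all $h$ and $s$, one has $\theta(s)>0$ if and only if $u_s(w,n)<\eta$ for some $w\ge n\ge1$.
\end{theorem}

The mechanism is simple to describe. A dual path can cut a strong defect of length $n$ at about $n$ places, and it then needs one arm in each half-plane. This suggests the cost $f(n)$, which tends to $0$ exactly when $q>2$. The renormalization is of the kind used in \cite{NS86,DGT23}: two bad blocks are unlikely, and a single one is bridged by a long arc. With only two half-planes, we cannot afford to lose anything in the exponent when separating them. The main new step, Lemma~\ref{lem:dec}, does this at the price of a constant.

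\paragraph{Open problem} It is predicted that $s_c(q,0)=p_c$ for $q\in(2,4]$, meaning that a single line orders however weak it is. We do not prove this. Our result for weak enhancements requires a wide strip.

\subsection{Preliminaries}

\paragraph{Further notation} A subset of the plane stands for the subgraph of $\Z^2$ that it contains, and $\|\cdot\|$ is the sup-norm. Measures with $s=p_c$ are called \emph{homogeneous}, and we then drop $s$ from the notation. We omit integer parts where they play no role; at bounded scales, inequalities up to constants follow from finite energy. Unless stated otherwise, constants $c,C>0$ depend only on $q$.

We freely use the FKG inequality, monotonicity in $s$ and in the boundary condition, the domain Markov property and planar duality \cite{Gri06}. Wiring two boundary classes together changes probabilities by a factor of at most $q$.

\paragraph{Crossing estimates} Our main input is the following result of \cite{DST17}, valid for $q\in[1,4]$.
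\begin{quote}
(RSW) For $\rho\ge1$ there is $c(\rho)>0$ with the following property. Take a rectangle with side lengths in $[n,\rho n]$, and the homogeneous measure on its $n/\rho$-neighbourhood with any boundary condition. Then the rectangle is crossed in a prescribed direction by an open path with probability at least $c(\rho)$. The same is true for dual paths.
\end{quote}
The bound for open paths persists for $s\ge p_c$. The bound for dual paths persists on subgraphs, absent edges being closed. Let $R=[a,a+\ell]\times[b,b+k]$. Applying (RSW) to disjoint squares along $R$ gives
\begin{equation}\label{eq:flat}
\begin{aligned}
\mu(R\text{ has an open horizontal crossing}\mid\mathcal F)&\le Ce^{-c\ell/k},\\
\phi_s(R\text{ has no open vertical crossing})&\le Ce^{-c\ell/k},
\end{aligned}
\end{equation}
where $\mathcal F$ is generated by the edges that do not meet $(a,a+\ell)\times(b-k,b+2k)$.

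We also need two standard mixing bounds.

\begin{lemma}\label{lem:mix}
Let $x\in\Z^2$ and $0\le2r\le R$.
\begin{enumerate}
\item[(i)] Let $G$ be a finite subgraph of $\Z^2$, and let $E$ be an increasing event depending on the edges inside $Y=\{y:2r\le\|y-x\|\le R\}$. If $\xi$ only wires vertices of $Z=\{y:\|y-x\|<r\text{ or }\|y-x\|\ge2R\}$, then $\phi^\xi_G(E)\le C\phi^0_G(E)$.
\item[(ii)] If $E$ is a decreasing event depending on the edges of $x+\Lambda_R$, then $\phi^0_{x+\Lambda_{2R},s}(E)\le C\phi^1_{x+\Lambda_{2R},s}(E)$. Hence $\phi^\xi_{x+\Lambda_{2R},s}(E)$ is within a factor $C$ of $\phi_s(E)$ for every $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $D=\{Y\not\lr Z\}$. Given the edges inside $Y$, (RSW) provides dual circuits separating $Y$ from $Z$ with probability at least $c$. So $c\,\phi_G^\xi(E)\le\phi_G^\xi(E\cap D)$. Now condition on the clusters that meet $Z$. On $D$, the remaining edges follow a free measure on a subgraph of $G$, so $E$ has conditional probability at most $\phi^0_G(E)$.

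(ii) Given the edges of $x+\Lambda_R$, an open circuit surrounds this box in $x+\Lambda_{2R}$ with probability at least $c$. Given the outermost such circuit, $E$ has probability at most $\phi^1_{x+\Lambda_{2R},s}(E)$.
\end{proof}

\paragraph{Organization of the paper} The function $f$ is studied in Section~\ref{s:arm}. Theorem~\ref{thm:3} is proved in Section~\ref{s:crit}, and Theorems~\ref{thm:1} and~\ref{thm:2} in Section~\ref{s:main}.

\section{The one-arm probability in the half-plane}\label{s:arm}

All measures in this section are homogeneous. Let $B_n=\Lambda_n\cap\HH$, $\partial B_n=\{x\in\HH:\|x\|=n\}$ and $\pi(r,n)=\mu(\partial B_r\lr\partial B_n)$.

\begin{theorem}\label{thm:arm}
For $1\le r\le n$,
\begin{equation}\label{eq:qm}
\pi(2n)\ge c\,\pi(n)\qquad\text{and}\qquad\pi(r,n)\le C\pi(n)/\pi(r).
\end{equation}
If $q\neq2$, there exists $\delta=\delta(q)\in(0,1]$ such that
\begin{equation}\label{eq:f}
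\frac{f(n)}{f(r)}\le C\Big(\frac rn\Big)^{\delta}\quad\text{if }q>2,\qquad
\frac{f(n)}{f(r)}\ge c\Big(\frac nr\Big)^{\delta}\quad\text{if }q<2.
\end{equation}
\end{theorem}

Bounds of this type, derived from the parafermionic observable, are due to Duminil-Copin, Manolescu and Tassion \cite{DMT21}. We give a full proof because we need this two-scale form, including at $q=4$, where crossings to a free boundary are not available.

We first show that arms can be steered. Let $T_n$ be the event that $0$ is connected inside $B_n$ to the top side of $B_n$.

\begin{lemma}\label{lem:steer}
We have $\pi(n)\le C\mu(T_n)$, and \eqref{eq:qm} holds.
\end{lemma}

\begin{proof}
Let $m\le n\le2m$. The event $T_n$ occurs if $T_m$ does, $[-m,m]\times[m/2,m]$ is crossed horizontally, and $[-m,m]\times[m/2,n]$ is crossed vertically. By FKG and (RSW),
\begin{equation}\label{eq:T}
\mu(T_n)\ge c_0\,\mu(T_m).
\end{equation}
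Take $m=\lceil n/2\rceil$ and a small $\ep>0$, and consider an open path in $B_n$ from $0$ to $\partial B_n$. If it reaches height $\ep n$, two further crossings produce $T_n$ as above. Otherwise $0\lr\partial B_m$, and $[m,n]\times[0,\ep n]$ or its mirror image is crossed horizontally. By \eqref{eq:flat}, for $n$ large,
\[
\pi(n)\le C(\ep)\mu(T_n)+Ce^{-c/\ep}\pi(m).
\]
Fix $\ep$ with $Ce^{-c/\ep}\le c_0/2$. Then $\pi(n)/\mu(T_n)\le C(\ep)+\frac12\pi(m)/\mu(T_m)$, so this ratio is bounded. Together with \eqref{eq:T}, this gives the first part of \eqref{eq:qm}.

For the second part, take a new small $\ep>0$ and let $r$ be large with $4r\le n$. Let $E$ be the event that $[-2r,2r]\times[\ep r,2r]$ is connected to $\partial B_n$. If $\partial B_r\lr\partial B_n$ and $E$ fails, then $[r,2r]\times[0,\ep r]$ or its mirror image is crossed horizontally, and $\partial B_{2r}\lr\partial B_n$. Thus
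\[
\pi(r,n)\le\mu(E)+Ce^{-c/\ep}\pi(2r,n).
\]
Let $\ell=\lfloor\ep r/10\rfloor$. With probability at least $c(\ep)$, all $\ell\times2\ell$ and $2\ell\times\ell$ rectangles with corners in $\ell\Z^2$ that lie in $[-3r,3r]\times[\ep r/2,3r]$ are crossed the long way. These crossings join any path realizing $T_r$ to any path realizing $E$. By FKG, $c(\ep)\mu(T_r)\mu(E)\le\pi(n)$.

For $\ep$ small, it follows that $g(r):=\pi(r,n)\pi(r)/\pi(n)$ satisfies $g(r)\le C(\ep)+\frac12g(2r)$. Since $g(r)\le C$ for $n/4\le r\le n$, the function $g$ is bounded. Small values of $r$ follow by monotonicity.
\end{proof}

The next identity comes from Smirnov's parafermionic observable \cite{Smi10}; see also \cite{Dum12,DST17}. Write $\tau_n(x)=\phi^0_{B_n}(0\lr x)$ and set
\[
A_n=\sum_{x\in\text{bottom}\setminus\{0\}}\tau_n(x),\qquad
F_n=\frac{\sqrt q}{2}\sum_{x\in\text{left}\,\cup\,\text{right}}\tau_n(x)+\sum_{x\in\text{top}}\tau_n(x).
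\]
The sums run over the sides of $B_n$, and each corner belongs to two sides.

\begin{lemma}\label{lem:para}
For every $n\ge1$, $F_n+(\frac q2-1)A_n=1+\sqrt q$.
\end{lemma}

\begin{proof}
By continuity we may assume that $q<4$. Define $\lambda\in(0,1)$ by $2\cos(\lambda\pi/2)=\sqrt q$.

Around each vertex of $B_n$, join the midpoints of the four incident edges of $\Z^2$ by counterclockwise segments. These segments form loops if one turns right at the midpoints of open edges and left at all other midpoints. By Euler's formula, $\phi^0_{B_n}(\omega)$ is proportional to $\sqrt q^{\,\#\text{loops}}$.

Let $\gamma$ be the loop through $m_0=(0,-\frac12)$, started and ended there. It is the outer boundary of the cluster of $0$. For a segment $e$ of $\gamma$, let $\vartheta(e)$ be $-3\pi/4$ plus the total rotation of $\gamma$ from its first segment to $e$. The last segment has $\vartheta=3\pi/4$. Set $J(e)=\phi^0_{B_n}[e^{i\lambda\vartheta(e)}\mathbf 1_{e\in\gamma}]$. For a midpoint $m$, let $D(m)$ be the sum of $J$ over the segments entering $m$, minus the sum over those leaving it. Clearly $\sum_mD(m)=0$.

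If $m$ is the midpoint of an edge of $B_n$, then $D(m)=0$. Indeed, switching this edge pairs the configurations where $\gamma$ visits $m$ once with those where it visits $m$ twice, and the former have $\sqrt q$ times the weight of the latter. Suppose the single visit has angles $\vartheta\to\vartheta\pm\pi/2$. Then the two visits have angles $\vartheta\to\vartheta\mp\pi/2$ and $\vartheta\pm\pi\to\vartheta\pm\pi/2$. With $z=e^{\pm i\lambda\pi/2}$, the pair contributes a multiple of
\[
\sqrt q\,(1-z)+(1-z^{-1})+(z^2-z),
\]
which vanishes since $\sqrt q=z+z^{-1}$.

Let $m\neq m_0$ be the midpoint of an edge leaving $B_n$ at $x$. Then $\gamma$ visits $m$ if and only if $0\lr x$, with angles $\vartheta_m-\pi/4\to\vartheta_m+\pi/4$. Here $\vartheta_m$ equals $0$ at the top, $\pm\pi/2$ on the left and right, and $\pm\pi$ at the bottom. So $D(m)=-2i\sin(\lambda\pi/4)e^{i\lambda\vartheta_m}\tau_n(x)$. Finally, $D(m_0)=2i\sin(3\lambda\pi/4)$.

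Take imaginary parts in $\sum_mD(m)=0$. The claim follows from $\cos(\lambda\pi)=q/2-1$ and $\sin(3\lambda\pi/4)/\sin(\lambda\pi/4)=1+\sqrt q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Only \eqref{eq:f} remains. We claim that
\begin{equation}\label{eq:FA}
F_n\le Cf(n)\qquad\text{and}\qquad A_{4n}-A_n\ge cf(n).
\end{equation}
If $x\in\partial B_n$ and $0\lr x$, then both $0$ and $x$ are connected to distance $n/5$. The box $B_n$ lies in a half-plane having $x$ on its boundary. Lemma~\ref{lem:mix}(i) and \eqref{eq:qm} therefore give $\tau_n(x)\le C\pi(n)^2$, which proves the first bound.

Next, let $x=(k,0)$ with $n<|k|\le2n$. Then $0\lr x$ if $T_n$ and its translate by $x$ occur and $[-3n,3n]\times[n/2,n]$ is crossed horizontally. By Lemmas~\ref{lem:mix}(i) and~\ref{lem:steer}, $\phi^0_{B_{2n}}(T_n)\ge c\pi(n)$. So $\tau_{4n}(x)\ge c\pi(n)^2$ by FKG. Since $\tau_n$ increases with $n$, the second bound follows.

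Let $q>2$. By Lemma~\ref{lem:para}, $F_n$ is non-increasing, and \eqref{eq:FA} gives
\[
F_n-F_{4n}\ge cf(n)\ge c'F_n .
\]
Thus $F_n$ is comparable to $f(n)$ and loses a fixed fraction of its value from $n$ to $4n$. This gives \eqref{eq:f}.

Let $q<2$. Now $F_n$ is non-decreasing and $F_{4n}-F_n\ge cf(n)\ge c'F_n$. As $f(m)\le Cf(\lfloor m/4\rfloor)\le C'F_m$, the quantities $F_m$ and $f(m)$ are again comparable, and \eqref{eq:f} follows.
\end{proof}

\section{The finite-size criterion}\label{s:crit}

We deduce Theorem~\ref{thm:3} from two lemmas. The first one compares two scales.

\begin{lemma}[renormalization inequality]\label{lem:ren}
For all $h$ and $s$, and all integers $1\le n\le w\le N\le W$,
\[
u_s(W,N)\le Ce^{-cW/N}+C\Big(\frac Ww\Big)^2u_s(w,n)^2+C\,\frac WN\,\frac{f(N)}{f(w)}\,u_s(w,n).
\]
\end{lemma}

The second one will be used when the criterion fails. Passing from such a failure to crossing bounds, and then to polynomial decay, is a classical route; see \cite{Kes82}, and \cite{DTT18} for rectangles of adjusted shape. Let $v_s(M,n)$ be the $\phi_s$-probability that $[-Mn,Mn]\times[-n,n]$ is not crossed horizontally by an open path.

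\begin{lemma}\label{lem:cut}
Fix an integer $M\ge1$. For $m$ large, $v_s(m)\ge c(M)\,v_s(M,\lfloor m/2M\rfloor)$. If $\liminf_nv_s(M,n)>0$, then the bounds of Theorem~\ref{thm:2}(i) hold.
\end{lemma}

We will repeatedly use the following gluing property. Call $j\in\Z$ \emph{good} for $(w,n)$ if the translate of $\cG(w,n)$ by $(jw,0)$ occurs, and \emph{bad} otherwise. The horizontal crossings associated with good indices $j$ and $j+1$ both meet the vertical crossing associated with $j+1$. Hence, if $a,a+1,\dots,b$ are good, then $[aw,(b+2)w]\times[-n,n]$ is crossed horizontally.

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $\eta$ be small, and assume that $u_s(w_0,n_0)<\eta$. Set $t_0=\eta$ and
\[
t_{k+1}=t_k^{1+\delta/10},\qquad n_{k+1}=\lceil t_k^{-1/4}\rceil w_k,\qquad w_{k+1}=\lceil t_k^{-\delta/20}\rceil n_{k+1}.
\]
If $u_s(w_k,n_k)\le t_k$, then Lemma~\ref{lem:ren} and \eqref{eq:f} give
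\[
u_s(w_{k+1},n_{k+1})\le C\exp(-ct_k^{-\delta/20})+Ct_k^{7/5}+Ct_k^{1+\delta/5}.
\]
This is at most $t_{k+1}$ if $\eta=\eta(q)$ is small enough. Decreasing $\eta$ if needed, we obtain for every $k$ that
\begin{equation}\label{eq:scales}
u_s(w_k,n_k)\le t_k,\qquad w_{k+1}/w_k\le t_k^{-1/3},
\end{equation}
and that $\sum_k2t_k^{2/3}\le\frac12$.

With probability at least $\frac12$, for every $k$, all the indices $0\le j\le w_{k+1}/w_k$ are then good for $(w_k,n_k)$. On this event, $[0,w_{k+1}]\times[-n_k,n_k]$ has a horizontal crossing $P_k$ for every $k$. The vertical crossing of $[0,w_{k+1}]\times[-n_{k+1},n_{k+1}]$ meets both $P_k$ and $P_{k+1}$. So an infinite cluster meets $\{0\}\times[-n_0,n_0]$, and $\theta(s)>0$ by FKG.

Conversely, assume that $u_s(w,n)\ge\eta$ for all $w\ge n$. By \eqref{eq:flat}, we can choose $M$ such that $[0,Mn]\times[-n,n]$ is crossed vertically with probability at least $1-\eta/2$, for every $n$. Then $v_s(M,n)\ge\eta/2$ for every $n$. By Lemma~\ref{lem:cut}, the bounds of Theorem~\ref{thm:2}(i) hold, and in particular $\theta(s)=0$.
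\end{proof}

We turn to the proof of the lemmas, starting with the separation of the two half-planes. For $1\le n<r<N$, let
\[
\cA=\{x:r\le\|x\|\le N\},\quad S_-=[-N,-r]\times[-n,n],\quad S_+=[r,N]\times[-n,n].
\]
A \emph{crossing} of $S_\pm$ is a simple horizontal crossing that meets the vertical sides only at its endpoints. Let $X$ be the event that $S_-$ and $S_+$ both have open crossings, but that no open crossing of $S_-$ is connected in $\cA$ to an open crossing of $S_+$.

\begin{lemma}\label{lem:dec}
For all $h$ and $s$, and every boundary condition $\xi$,
\[
\phi^\xi_{\cA,s}(X)\le C\big(\pi(N)/\pi(r)\big)^2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:qm}, we may assume that $N\ge20r$. Write $P=\phi^\xi_{\cA,s}$.

\medskip\noindent\textbf{Step 1: one half-annulus.} Let $U=\cA\cap\{x_2\ge-n\}$. Let $\psi$ be the homogeneous measure on $U$ for which the bottom sides of $S_-$ and $S_+$ are wired together, the rest of the boundary being free. Let $\beta$ be the $\psi$-probability that no open path of $U$ joins these two sides. We claim that
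\begin{equation}\label{eq:beta}
\beta\le C\pi(N)/\pi(r).
\end{equation}
Indeed, $\beta$ is the probability of a dual path from the inner to the outer boundary of $U$. The dual of $\psi$ is a homogeneous measure on a subgraph of the dual half-plane $\{x_2\ge-n+\frac12\}$. Its boundary condition only wires vertices at distance less than $3r$, or at least $N$, from the point $(\frac12,-n+\frac12)$. Lemma~\ref{lem:mix}(i) gives $\beta\le C\pi(6r,N/2)$, and \eqref{eq:beta} follows from \eqref{eq:qm}.

\medskip\noindent\textbf{Step 2: above the lowest crossings.} A pair $\gamma=(\gamma_-,\gamma_+)$ of crossings of $S_-$ and $S_+$ cuts $\cA$ into an upper region $U_\gamma$ and a lower region $D_\gamma$, both of which are taken to contain $\gamma$. Let $\Gamma$ be the pair of lowest open crossings, when both exist. The event $\{\Gamma=\gamma\}$ depends only on the edges of $D_\gamma$. We claim that, on this event,
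\begin{equation}\label{eq:up}
P(\gamma_-\not\lr\gamma_+\text{ in }U_\gamma\mid\text{edges of }D_\gamma)\le q\beta.
\end{equation}
The conditional law of the remaining edges dominates the homogeneous measure in which $\gamma_-$ is wired, $\gamma_+$ is wired, and nothing else is. Up to a factor $q$, we may also wire $\gamma_-$ to $\gamma_+$. The resulting measure is $\psi$ conditioned on all the edges of $U\cap D_\gamma$ being open, so it dominates $\psi$. Finally, any open path of $U$ joining the two bottom sides contains a path from $\gamma_-$ to $\gamma_+$ in $U_\gamma$. This proves \eqref{eq:up}.

\medskip\noindent\textbf{Step 3: below the highest crossings.} Let $\Gamma'$ be the pair of highest open crossings. Define
\[
Y=\{\Gamma\text{ exists},\ \Gamma_-\not\lr\Gamma_+\text{ in }D_\Gamma\},\qquad
Y'=\{\Gamma'\text{ exists},\ \Gamma'_-\not\lr\Gamma'_+\text{ in }D_{\Gamma'}\}.
\]
The mirror image of Step 2 gives $P(Y')\le q\beta$. An open path from $\Gamma'_-$ to $\Gamma'_+$ in $D_{\Gamma'}$ must meet $\Gamma_-$ and $\Gamma_+$, and contains a path between them in $D_\Gamma$. Hence $Y\subset Y'$ and $P(Y)\le q\beta$.

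On $X$, the event $Y$ occurs and $\Gamma_-\not\lr\Gamma_+$ in $U_\Gamma$. The event $Y\cap\{\Gamma=\gamma\}$ depends only on the edges of $D_\gamma$. Summing \eqref{eq:up} over $\gamma$, we get $P(X)\le q\beta P(Y)\le(q\beta)^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ren}]
Write $u=u_s(w,n)$; good and bad refer to $(w,n)$. By \eqref{eq:flat}, the first term accounts for the vertical crossing in $\cG(W,N)$. It remains to bound the probability of the event $B$ that $[0,2W]\times[-N,N]$ is not crossed horizontally. On $B$, some index in $I=\{j:0\le jw\le2W\}$ is bad. If $N<6w$, a union bound and \eqref{eq:qm} conclude the proof, so assume that $N\ge6w$. Let $I'=\{i:|iw|\le5W\}$.

\medskip\noindent\textbf{Case 1.} Two bad indices $i,j\in I'$ satisfy $|i-j|\ge5$.

By Lemma~\ref{lem:mix}(ii), a given pair is bad with probability at most $Cu^2$. This case has probability at most $C(W/w)^2u^2$.

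\medskip\noindent\textbf{Case 2.} Some $j\in I$ is bad, and all $i\in I'$ with $|i-j|\ge5$ are good.

Let $z=(jw,0)$ and $r=5w$. By gluing, there are horizontal crossings $P_-$ of $[-4W,jw-r]\times[-n,n]$ and $P_+$ of $[jw+r,5W]\times[-n,n]$. In particular, $z+S_-$ and $z+S_+$ are crossed. The vertical crossing associated with $j+5$ joins every open crossing of $z+S_+$ to $P_+$. The one associated with $j-6$ does the same for $z+S_-$ and $P_-$.

On $B$, the paths $P_-$ and $P_+$ are not connected in the strip $\{|x_2|\le N\}$, so the translate of $X$ by $z$ occurs. Whether $j$ is bad depends only on the edges of $z+\Lambda_{2w}$, which is disjoint from $z+\cA$. By Lemma~\ref{lem:dec}, $B$ and this case occur together with probability at most
\[
C\,|I|\,u\Big(\frac{\pi(N)}{\pi(5w)}\Big)^2\le C'\,\frac WN\,\frac{f(N)}{f(w)}\,u.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
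Let $n=\lfloor m/2M\rfloor$, and take $m$ so large that $n>4h$. Consider a dual vertical crossing of $[-Mn,Mn]\times[-n,n]$. Add a dual horizontal crossing of $[-\frac m2,\frac m2]\times[\frac n2,n]$, a dual vertical crossing of $[-\frac m2,\frac m2]\times[\frac n2,2m]$, and such crossings of the mirror images of these rectangles. Together, they cross $\Lambda_m$ vertically. The four added rectangles are at distance at least $n/4$ from $\Sigma_h$, so (RSW) and FKG give the first claim.

Assume now that $\liminf_nv_s(M,n)>0$, and let constants depend on $h$ and $s$. Then $v_s(n)\ge c$ for all $n$, and (RSW) gives $v_s(n)\le1-c$. For $n>4h$, consider the wired measure on the annulus $\{n/4\le\|x\|\le8n\}$. By Lemma~\ref{lem:mix}(ii), each of the boxes $(\pm5n,0)+\Lambda_n$ has a dual vertical crossing with probability at least $c$. By (RSW), each of $[-7n,7n]\times[\frac n2,n]$ and its mirror image has a dual horizontal crossing with probability at least $c$. These four paths contain a dual circuit around $\Lambda_{n/4}$.

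By FKG, the annulus contains such a circuit with probability at least $c$, whatever the configuration outside. A box $\Lambda_m$ contains $c\log m$ disjoint annuli of this form for $m$ large, and the polynomial bound follows.
\end{proof}

\section{Proofs of the main theorems}\label{s:main}

In this section, constants may depend on $q$, $h$ and $s$.

\subsection{Lower bounds on $v_s(n)$}

We first count the dual paths that go straight through the defect.

\begin{proposition}\label{prop:low}
For every $q\in[1,4]$ and $n\ge1$,
\[
v_s(3,n)\ge\frac{c\,f(n)}{\sum_{k=1}^n\pi(k)^2}.
\]
\end{proposition}

\begin{proof}
Wiring all the vertices of $\Sigma_h$ together and to infinity shows that $\phi_s$ is dominated by a measure $\nu$ with the following description. The edges of $\Sigma_h$ are independent and open with probability $s$. The dual configurations above and below $\Sigma_h$ are two further independent copies of $\mu$.

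For $|x|\le n$, let $I_x$ be the event that
\begin{itemize}
\item the $2h+1$ edges of $\Sigma_h$ between the abscissae $x$ and $x+1$ are closed;
\item the dual version of $T_n$ occurs upwards from $(x+\frac12,h+\frac12)$ and downwards from $(x+\frac12,-h-\frac12)$.
\end{itemize}
On $I_x$, the rectangle $[-3n,3n]\times[-n,n]$ is not crossed horizontally. Let $Z=\sum_x\mathbf 1_{I_x}$. By Lemma~\ref{lem:steer}, $\nu[Z]\ge cf(n)$.

Let $k=|x-y|\ge1$. If the translates of $T_n$ to $x$ and $y$ both occur in the same half-plane, then both points are connected to distance $k/5$. If moreover $4k<n$, there is a path from distance $4k$ to distance $n$ around $x$. By Lemma~\ref{lem:mix}(i) and \eqref{eq:qm}, this has probability at most $C\pi(k)^2\cdot\pi(n)/\pi(k)$. Therefore $\nu(I_x\cap I_y)\le C\pi(k)^2\pi(n)^2$, and
\[
\nu[Z^2]\le Cf(n)\sum_{k=1}^n\pi(k)^2.
\]
We conclude with $v_s(3,n)\ge\nu(Z>0)\ge\nu[Z]^2/\nu[Z^2]$.
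\end{proof}

For $q=2$ this bound loses a logarithm. We use the Pfaffian structure of the Ising model instead.

\begin{proposition}\label{prop:ising}
If $q=2$, then $\inf_nv_s(n)>0$.
\end{proposition}

\begin{proof}
Let $n>h$. Let $P$ be the measure with defect on $R=[-n,n]\times[-3n,3n]$, with the left and right sides wired together and the top and bottom free. By monotonicity and Lemma~\ref{lem:mix}(ii),
\[
P(R\text{ is not crossed horizontally})\le\phi^0_{\Lambda_{2n},s}(\Lambda_n\text{ is not crossed horizontally})\le Cv_s(n).
\]
By duality, the left side is the correlation $\langle\sigma_a\sigma_b\rangle$ in a free Ising model on the dual graph, where $a$ and $b$ are the faces above and below $R$. The coupling $J^*$ of the edge dual to $e$ satisfies $\tanh J^*=1-p_e$.

Delete the duals of the vertical edges of $\Sigma_h$, which decreases this correlation. What remains is a planar graph $D\ni a$ and its mirror image, joined by $2n$ chains of $2h+1$ edges. Each chain is equivalent to one edge with $\tanh J^*=t:=(1-s)^{2h+1}$. Let $g(t)$ be the correlation of $\sigma_a$ and $\sigma_b$ in this model, as a function of $t$.

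Let $x_1,\dots,x_{2n}$ be the endpoints of the chains in $D$. The vertices $a,x_1,\dots,x_{2n}$ lie in cyclic order on the outer face of $D$. By \cite{GBK78}, the correlation in $D$ of an even number of them is the Pfaffian of their pair correlations. Let $K$ be the antisymmetric matrix with $K_{ij}=\langle\sigma_{x_i}\sigma_{x_j}\rangle_D$ for $i<j$, and let $m_i=\langle\sigma_a\sigma_{x_i}\rangle_D$. Expanding the factors $1+t\sigma_{x_i}\sigma_{x_i'}$, where $x_i'$ is the mirror image of $x_i$, we find
\[
g(t)=\frac{\sum_St^{|S|}\langle\sigma_a\sigma_S\rangle_D^2}{\sum_St^{|S|}\langle\sigma_S\rangle_D^2}
=\frac{\det\begin{pmatrix}0&m^T\\-tm&I+tK\end{pmatrix}}{\det(I+tK)}
=t\,m^T(I+t^2K^TK)^{-1}m .
\]
Here $S$ runs over the subsets of $\{x_1,\dots,x_{2n}\}$. The middle equality is the expansion of the determinants in principal minors, and the last one uses the antisymmetry of $K$.

Hence $g(t)/t$ is non-increasing, and $g(t)\ge t\,g(t_c)/t_c$ with $t_c=1-p_c\ge t$. Finally, $g(t_c)$ is the probability of a dual vertical crossing in a homogeneous $2n\times(6n-2h)$ rectangle with wired sides and free top and bottom. By monotonicity and (RSW), applied in a taller rectangle, $g(t_c)\ge c$.
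\end{proof}

\subsection{Upper bound on $v_s(n)$ in the ordered phase}

\begin{proposition}\label{prop:up}
If $q>2$ and $\theta(s)>0$, then $v_s(n)\le Ce^{C(\log\log n)^2}f(n)$ for $n\ge3$.
\end{proposition}

\begin{proof}
For $w$ large, let $\bar u(w)=u_s(w,\lfloor w/\log^2w\rfloor)$, so that $v_s(w)\le\bar u(w)$.

We begin with a polynomial bound. By Theorem~\ref{thm:3}, there are scales satisfying \eqref{eq:scales}. Choose $k$ with $w_k\le\lfloor w/\log^2w\rfloor<w_{k+1}$. Gluing translates of $\cG(w_k,n_k)$ and using \eqref{eq:flat}, we get
\[
\bar u(w)\le Ce^{-c\log^2w}+Ct_k^{2/3}\log^2w.
\]
Moreover $w_{k+1}\le w_0\prod_{i\le k}t_i^{-1/3}\le w_0t_k^{-C}$. Hence there is $a>0$ such that $\bar u(w)\le w^{-a}$ for $w$ large.

By \eqref{eq:qm}, there is $C_0$ such that $f(m')/f(m)\ge c(m/m')^{C_0}$ for $m\le m'$. Fix $b>0$ with $(2+C_0)b<a(1-b)$. For $W$ large, apply Lemma~\ref{lem:ren} with $N=\lfloor W/\log^2W\rfloor$, $w=\lceil W^{1-b}\rceil$ and $n=\lfloor w/\log^2w\rfloor$. The first term is at most $f(W)$. The choice of $b$ ensures that $C(W/w)^2\bar u(w)\le f(W)/f(w)$. Also $f(N)\le C(\log W)^{2C_0}f(W)$. Altogether,
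\[
\frac{\bar u(W)}{f(W)}\le1+(\log W)^C\,\frac{\bar u(w)}{f(w)}.
\]
After $O(\log\log W)$ iterations we reach a bounded scale, and the claim follows.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $q<2$. By \eqref{eq:f}, $\sum_{k\le n}\pi(k)^2=\sum_{k\le n}f(k)/k\le Cf(n)$, so $v_s(3,n)\ge c$ by Proposition~\ref{prop:low}. For $q=2$, Proposition~\ref{prop:ising} gives $v_s(1,n)\ge c$. In both cases, Lemma~\ref{lem:cut} shows that the bounds in (i) hold for every $s<1$. In particular $s_c=1$.

Let $q>2$. The probability $\phi_s(\cG(w,n))$ is the increasing limit of the continuous functions $s\mapsto\phi^0_{\Lambda_m,s}(\cG(w,n))$. By Theorem~\ref{thm:3}, the set $\{s:\theta(s)>0\}$ is therefore open in $[p_c,1)$. It does not contain $p_c$, by (RSW), and $\theta$ is non-decreasing. So this set is $(s_c,1)$.

For $s\le s_c$ the criterion fails, and (i) was obtained at the end of the proof of Theorem~\ref{thm:3}. For $s>s_c$, the upper bounds in (ii) are Proposition~\ref{prop:up} and \eqref{eq:f}. Since \eqref{eq:f} also gives $\sum_k\pi(k)^2<\infty$, the lower bound follows from Proposition~\ref{prop:low} and Lemma~\ref{lem:cut}.
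\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We have just seen that $s_c=1$ for $q\le2$. Let $q>2$. By \eqref{eq:flat}, we can fix $w$ such that $[0,w]\times[-1,1]$ is crossed vertically with probability at least $1-\eta/2$, for every $s$. Each edge of the axis is open with probability at least $s/(s+q(1-s))$. For $s$ close to $1$, the segment $[0,2w]\times\{0\}$ is thus entirely open with probability greater than $1-\eta/2$. Then $u_s(w,1)<\eta$, and $s_c<1$ by Theorem~\ref{thm:3}.

Now fix $s>p_c$, and consider the free measure on $\Z^2$ with parameter $s$ on every edge. Its dual connectivities decay exponentially \cite{BD12}. It therefore gives $\cG(n,n)$ a probability greater than $1-\eta$ for some $n$. The same is true of the free measure with parameter $s$ on $\Lambda_h$, for $h$ large. This last measure is dominated by $\phi_s$, since $\Lambda_h\subset\Sigma_h$. As $\eta$ does not depend on $h$, Theorem~\ref{thm:3} gives $s_c(q,h)\le s$ for $h$ large.
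\end{proof}

\begin{proof}[Proof of \eqref{eq:potts}]
By (RSW), there are almost surely open circuits around arbitrarily large boxes, so the infinite cluster is unique. By FKG and horizontal translation invariance, $\phi_s(0\lr x)\ge\theta(s)^2$ for every $x\in\Z\times\{0\}$. The Edwards--Sokal coupling \cite{Gri06} then gives $\mathbf P(\sigma_0=\sigma_x)\ge\frac1q+(1-\frac1q)\theta(s)^2$.
\end{proof}

\end{document}
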